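\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{question*}{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
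\DeclareMathOperator{\PGU}{PGU}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mass}{mass}

\begin{document}

\title[Unramified nonsolvable extensions]{Unramified nonsolvable extensions of number fields \\ ramified only at one prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd regular prime, for instance $3$, $5$ or $7$. We prove that every finite group is the Galois group of an everywhere unramified extension of number fields whose discriminants are, up to sign, powers of $p$. For $p=2$ we prove the same for elementary abelian groups of odd order, so that every positive integer divides the degree of a number field ramified only at $2$. The proof uses the trace formula for definite unitary groups modulo a power of $p$.
\end{abstract}

\maketitle

Number fields in which a single small prime ramifies are hard to construct, apart from those supplied by class field theory. (Throughout, ``ramified only at $p$'' places no condition at infinity.) Gross \cite{Gross1} conjectured that each prime $p$ is the only ramified prime of some nonsolvable Galois extension of $\Q$.

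The conjecture is now a theorem. Classical cusp forms of level $1$ account for $p\geq 11$, by Serre and Swinnerton-Dyer \cite{Serre1}. Demb\'el\'e \cite{Dembele} treated $p=2$, and Demb\'el\'e, Greenberg and Voight \cite{DGV} treated $p=3$ and $p=5$, by computing Hilbert modular forms; Roberts \cite{Roberts} found a polynomial for one of the fields with $p=5$. Dieulefait \cite{Dieulefait} settled $p=7$ with a Siegel modular form of genus $2$. Each of these constructions gives finitely many nonabelian composition factors, all involved in $\GL_2$ or $\GSp_4$ over a finite field. One is therefore led to ask for much more.

\begin{question*}
Let $p$ be a prime. Is every finite group the Galois group of an extension $L/K$ of number fields which are ramified over $\Q$ only at $p$? Can $L/K$ be taken to be unramified even at $p$?
\end{question*}

With no condition on the discriminant of $K$, every finite group is the group of an unramified extension, by Fr\"ohlich \cite{Frohlich}. For fields ramified only at $p$, Hajir, Maire and Ramakrishna \cite{HMR} construct infinite $p$-class field towers. Primes other than $p$ in the order of the group are more difficult. A question of Milne \cite[Chapter I, \S4]{Milne} asks which primes divide the degree of the maximal extension unramified outside a given set. Following work of Chenevier \cite{Chenevier}, Chenevier and Clozel \cite{CC} proved that every integer divides this degree as soon as \emph{two} primes are allowed to ramify, and they note that their method does not reach a single prime.

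We answer both parts of the question for odd regular primes, which include the primes $3$ and $5$ of \cite{DGV} and the prime $7$.

\begin{thmA}
Let $p$ be an odd regular prime, $G$ a finite group, and $S$ a finite set of primes containing $p$. There is a Galois extension $L/K$ of totally complex number fields with the following properties.
\begin{enumerate}
\item $\Gal(L/K)\cong G$.
\item $L/\Q$ is ramified only at $p$.
\item Every prime of $K$ above $S$ splits completely in $L$. In particular, $L/K$ is unramified at every place.
\end{enumerate}
\end{thmA}

Taking $G$ nonsolvable and passing to the Galois closure recovers the main theorems of \cite{DGV} and \cite{Dieulefait}, with no machine computation. For $p=2$ we obtain fewer groups, but enough to answer Milne's question.

\begin{thmB}
For $p=2$, the conclusion of Theorem A holds for $G=(\Z/\ell\Z)^k$, for every odd prime $\ell$ and every $k\geq1$. In particular, every positive integer divides the degree of a nonsolvable Galois number field ramified only at $2$.
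\end{thmB}

Our fields come from modular forms of level $1$ on a definite unitary group of prime rank $N$ attached to $\Q(\zeta_{p^n})$, with $n$ large. We show that some of these forms have Satake parameters in general position modulo $p$ at finitely many given primes (Theorem \ref{generic}). As in Serre \cite{Serre2} and in \cite{CC}, the aim is to isolate the central term of the trace formula. Modulo $p$ we cannot do so by its size. Instead we insert Drinfeld's test function at auxiliary primes, and use the fact that there are more auxiliary primes than there are other terms. The resulting extensions are in general wildly ramified above $p$. A second, group-theoretic argument removes this ramification (Lemmas \ref{tame} and \ref{wild}).

Section 1 collects what we need about unitary groups, and Section 2 contains the trace formula argument. Theorems A and B are proved in Sections 3 and 4. Section 5 describes the cases of the question that we have not been able to settle.

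\section{A review of modular forms on definite unitary groups}

Fix a regular prime $p$, where $p=2$ counts as regular, and an odd prime $N\neq p$. Let $v_p$ be the valuation with $v_p(p)=1$, and let $\Omega$ be the maximal extension of $\Q$ ramified only at $p$. For $n\geq2$ put $E_n=\Q(\zeta_{p^n})$, and let $E_\infty=\bigcup_n E_n$.

In this section $n\geq 3$ and $E=E_n$. Let $F$ be the maximal real subfield of $E$, let $d=[F:\Q]$, and let $\mu$ be the group of roots of unity in $E$. Thus $v_p(\#\mu)=n$ and $N\nmid\#\mu$.

Let $U$ be the unitary group over $F$ of the form $x_1\bar x_1+\dots+x_N\bar x_N$ on $E^N$. Choose a lattice containing $\Z_E^N$ which is maximal among those on which the form takes integral values, and let $\cK\subset U(\A_f)$ be its stabilizer; here $\A_f$ is the ring of finite adeles of $F$. The lattice agrees with $\Z_E^N$ away from $p$, so $\cK$ is hyperspecial away from $p$. Our space of modular forms, in the sense of Gross \cite{Gross2}, is the module $\cM$ of $\Z_{(p)}$-valued functions on the finite set $U(F)\backslash U(\A_f)/\cK$.

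\subsection*{Hecke operators and Galois representations}

Call a prime $\fq$ of $E$ \emph{split} if $\fq\neq\bar\fq$. Its norm $q$ is congruent to $1$ modulo $p^n$, and $\fq$ identifies the corresponding local component of $U$ with $\GL_N(E_\fq)$. Let $\cH_\fq$ be the spherical Hecke algebra of this group over $\Z_{(p)}$. Let $\varpi$ be a uniformizer, and let $T_i\in\cH_\fq$ be the characteristic function of the double coset of $\mathrm{diag}(\varpi,\dots,\varpi,1,\dots,1)$, with $i$ entries $\varpi$. We normalize the Satake isomorphism
\[ \cH_\fq\xrightarrow{\ \sim\ }\Z_{(p)}[t_1^{\pm1},\dots,t_N^{\pm1}]^{S_N},\qquad f\mapsto\hat f, \]
so that $q^{i(i-1)/2}T_i$ goes to the elementary symmetric polynomial $e_i$. We use the following facts; see Macdonald \cite[Chapters III and V]{Macdonald}.
\begin{enumerate}
\item[(H1)] If $\hat f$ is a polynomial, then $f$ is supported on integral matrices. If $\hat f$ is homogeneous of degree $j$, then $f$ is supported on matrices whose determinant has valuation $j$.
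\item[(H2)] The characteristic function of the integral matrices whose determinant has valuation $j$ goes to the complete symmetric polynomial $h_j$.
\item[(H3)] The value $f(1)$ is congruent modulo $q-1$ to the constant term of $\hat f$. Indeed, the transform of a double coset is a power of $q$ times a Hall--Littlewood polynomial with parameter $q^{-1}$, and this reduces modulo $q-1$ to a monomial symmetric function.
\end{enumerate}

An \emph{eigensystem} is a system of eigenvalues of the algebras $\cH_\fq$ on $\cM\otimes\overline{\Q}_p$. It assigns to each split $\fq$ an unordered $N$-tuple $t_\fq=(t_{\fq,1},\dots,t_{\fq,N})$ of $p$-adic units. By base change \cite[Corollaire 5.3]{Labesse} and the work of Shin \cite{Shin} and Chenevier and Harris \cite{CH}, each eigensystem has an associated $p$-adic representation of $\Gal(\overline{E}/E)$, unramified outside $p$; see Guerberoff \cite{Guerberoff} for this deduction. Its reduction is a continuous semisimple representation
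\begin{equation}\label{galrep}
\overline{\rho}:\Gal(\Omega/E)\to\GL_N(\overline{\F}_p)
\end{equation}
such that, for split $\fq$, the eigenvalues of the geometric Frobenius $\overline{\rho}(\Frob_\fq)$ are the reductions $\bar t_{\fq,i}$.

\subsection*{The trace formula}

Every element of $U(F)$ is semisimple, and its eigenvalues have absolute value $1$ under every complex embedding. For a compactly supported $\cK$-biinvariant function $f=\prod_v f_v$, we have $\tr(f\mid\cM)=\sum_\gamma J_\gamma(f)$, where $\gamma$ runs over the conjugacy classes of $U(F)$ and
\begin{equation}\label{J}
\begin{aligned}
J_\gamma(f)&=\sum_{x\in U_\gamma(F)\backslash U(\A_f)/\cK}\frac{f(x^{-1}\gamma x)}{\#\bigl(U_\gamma(F)\cap x\cK x^{-1}\bigr)}\\
&=\mathrm{vol}\bigl(U_\gamma(F)\backslash U_\gamma(\A_f)\bigr)\prod_v O_\gamma(f_v).
\end{aligned}
\end{equation}
Here $U_\gamma$ is the centralizer, $O_\gamma$ is the local orbital integral, and each local factor of $\cK$ has volume $1$. For central $\gamma$ we get $J_\gamma(f)=\mass(\cK)f(\gamma)$, where $\mass(\cK)$ is the volume of $U(F)\backslash U(\A_f)$.

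Let $\epsilon$ be the quadratic character of $E/F$. Shimura's mass formula for a maximal Hermitian lattice, in the form given by Gan, Hanke and Yu \cite{GHY}, reads
\begin{equation}\label{massformula}
\mass(\cK)=\prod_{i=1}^N 2^{-d}\,\bigl|L_F(1-i,\epsilon^i)\bigr|.
\end{equation}
(The Tamagawa number $2$ cancels the local factor at the unique ramified prime, which is $1/2$ because $N$ is odd.) The next lemma is the only place where regularity is used.

\begin{lem}\label{mass}
We have $v_p(\mass(\cK))=-Nn-v_p(N!)$.
\end{lem}

\begin{proof}
Let $\omega$ be the Teichm\"uller character. Put $q_0=p$ if $p$ is odd and $q_0=4$ if $p=2$. Up to sign, the $i$th factor of (\ref{massformula}) is the product of the numbers $\frac12L(1-i,\chi)$ over the primitive $\chi$ of conductor dividing $p^n$ with $\chi(-1)=(-1)^i$. Such a number differs from $\frac12L_p(1-i,\chi\omega^i)$ by an Euler factor, which is a $p$-adic unit. The character $\chi\omega^i$ runs over the products $\theta\psi$, where $\theta$ is an even power of $\omega$ and $\psi$ is one of $p^n/q_0$ characters of the second kind.

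We use Iwasawa's power series \cite[Theorem 7.10 and Lemma 7.12]{WashingtonBook}. If $\theta\neq1$, then $\frac12L_p(1-i,\theta\psi)$ is a value, on the open unit disc, of an integral power series with constant term $-\frac12B_{1,\theta\omega^{-1}}$. It is a unit because $p$ is regular. If $\theta=1$, it is a unit divided by $1-\psi(1+q_0)(1+q_0)^i$. Hence the $i$th factor has valuation
\[ -v_p\bigl(1-(1+q_0)^{ip^n/q_0}\bigr)=-n-v_p(i).\qedhere \]
\end{proof}

\section{Satake parameters in general position modulo $p$}

We need two preliminary results. The first limits the conjugacy classes that can occur in the trace formula, and the second supplies the test function at the auxiliary primes.

\subsection*{Small cyclotomic numbers}

The \emph{house} of an algebraic number is the largest absolute value of its conjugates. Part (a) below is the mean square argument of Cassels \cite{Cassels}. Part (b) is in the spirit of the height bound of Amoroso and Dvornicich \cite{AD}.

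\begin{lem}\label{small}
Let $C$ and $c$ be positive integers.
\begin{enumerate}
\item[(a)] There is a constant $a=a(p,C)$ such that $E_n$ contains at most $p^{an}$ algebraic integers of house at most $C$.
\item[(b)] Let $n$ be sufficiently large in terms of $p,C,c$. Let $\fd$ be a product of at most $c$ primes of $E_n$, not necessarily distinct, each lying over a rational prime $r\leq p^{cn}$ with $r\equiv1\pmod{p^n}$. Then every $x\in\fd^{-1}$ of house at most $C$ is an algebraic integer.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\zeta=\zeta_{p^n}$ and $0\leq j\leq n-2$. Each $x\in E_n$ has a unique expansion
\[ x=\sum_{0\leq i<p^j}x_i\zeta^i,\qquad x_i\in E_{n-j}, \]
and the $x_i$ are integral if $x$ is. Write $\|x\|^2$ for the mean of $|\sigma x|^2$ over the complex embeddings $\sigma$. The trace of $\zeta^i$ to $E_{n-j}$ vanishes for $0<|i|<p^j$, so $\|x\|^2=\sum_i\|x_i\|^2$. A nonzero algebraic integer $y$ has $\|y\|\geq1$. Therefore an algebraic integer of house at most $C$ has at most $C^2$ nonzero coordinates $x_i$. For $j=n-2$ these coordinates lie in a finite set independent of $n$, and (a) follows.

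For (b), put $g=c^2+1$ and $u=(2gC)^2$, and fix $j$ with $p^j\geq(c+1)u$. Consider the sums of $g$ distinct elements of the power basis of $E_{n-j}$. For large $n$ there are more than $p^{c^2n}$ of them, and $p^{c^2n}$ is at least the norm of $\fd$. So two of these sums are congruent modulo $\fd$. Their difference is a nonzero $\beta\in\fd\cap E_{n-j}$ of house at most $2g$. Now $\beta x$ is an algebraic integer of house at most $2gC$ with coordinates $\beta x_i$. Thus the set $I=\{i:x_i\neq0\}$ has at most $u$ elements.

Let $\xi$ be a primitive $p^j$th root of unity. The images of $x$ under $\Gal(E_n/E_{n-j})$ are
\[ x^{(l)}=\sum_{i\in I}x_i\zeta^i\xi^{il},\qquad 0\leq l<p^j. \]
Let $\fr$ be a prime dividing $\fd$. Its Galois conjugates are distinct, and $x$ fails to be integral at no more than $c$ primes. So at most $c$ of the $x^{(l)}$ fail to be $\fr$-integral. Hence there are $u$ consecutive values of $l$ for which $x^{(l)}$ is $\fr$-integral. The Vandermonde determinant of the $\xi^i$, $i\in I$, is a unit at $\fr$. It follows that every $x_i\zeta^i$ is $\fr$-integral, and so is $x$.
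\end{proof}

\subsection*{Drinfeld's function}

Let $\fr$ be a split prime of norm $r$ and let $k\geq1$. Define $\phi_\fr\in\cH_\fr$ by
\begin{equation}\label{phi}
\hat\phi_\fr=\sum_{i=1}^N\Bigl(\frac{t_i^N}{t_1\cdots t_N}\Bigr)^k.
\end{equation}
Up to a scalar, this is a central translate of the function that Drinfeld used to count points on his modular varieties. Its orbital integrals are known \cite[Chapter 4]{Laumon}, and we prove the little that we need.

\begin{lem}\label{drinfeld}
\begin{enumerate}
\item[(a)] We have $\phi_\fr(1)=r^{-kN(N-1)/2}\prod_{i=1}^{N-1}(1-r^i)$.
\item[(b)] Let $\gamma\in\GL_N(E_\fr)$ be semisimple, with eigenvalues that are $\fr$-adic units, and let $P$ be its characteristic polynomial. If $P$ is a product of two coprime nonconstant polynomials, then $O_\gamma(\phi_\fr)=0$.
\item[(c)] Let $\gamma$ have unit eigenvalues, and suppose that $P$ is separable modulo $\fr$. Give volume $1$ to the maximal compact subgroup of the centralizer. Then the unit element of $\cH_\fr$ has orbital integral $1$, and $O_\gamma(\phi_\fr)$ is an element of $\Z_{(p)}$ which depends on $\gamma$ only through $P$.
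\end{enumerate}
\end{lem}

\begin{proof}
(a) We have $\sum_it_i^{Nk}=\sum_{i=1}^N(-1)^{i-1}i\,e_ih_{Nk-i}$. By (H2), the function with transform $e_ih_{Nk-i}$ takes the value $r^{i(i-1)/2}\binom Ni_r$ at the scalar matrix $\varpi^k$, where $\binom Ni_r$ is the number of subspaces of codimension $i$ in $\F_r^N$. Differentiating the identity
\[ \sum_{i=0}^N(-1)^ir^{i(i-1)/2}\binom Ni_rX^i=\prod_{i=0}^{N-1}(1-r^iX) \]
at $X=1$ shows that the function with transform $\sum_it_i^{Nk}$ takes the value $\prod_{i=1}^{N-1}(1-r^i)$ at $\varpi^k$. Dividing the transform by $e_N^k$ translates the function by $\varpi^k$ and multiplies it by $r^{-kN(N-1)/2}$.

(b) After conjugation, the centralizer of $\gamma$ lies in a Levi subgroup $\GL_a\times\GL_{N-a}$ with $0<a<N$. By parabolic descent, $O_\gamma(\phi_\fr)$ is a multiple of the orbital integral, on this subgroup, of the normalized constant term of $\phi_\fr$. The constant term has the same unitarily normalized Satake transform, which is (\ref{phi}) because (\ref{phi}) has degree $0$. Every monomial in (\ref{phi}) has degree $(N-a)k$ or $-ak$ in $t_1,\dots,t_a$. So the constant term vanishes on all elements whose first block has unit determinant, and in particular on the orbit of $\gamma$.

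(c) The order generated by $\gamma$ is maximal, so the centralizer acts transitively on the $\gamma$-stable lattices. This gives the first claim. The integral $O_\gamma(\phi_\fr)$ is a finite sum of values of $\phi_\fr$, each multiplied by the index of the stabilizer of a lattice in the maximal compact subgroup of the centralizer. Finally, $P$ determines the conjugacy class of $\gamma$ in $\GL_N(E_\fr)$.
\end{proof}

\subsection*{Isolating the central term}

Let $n_0\geq3$. Call a finite set $\Sigma$ of primes of $E_{n_0}$ \emph{admissible} if its members have degree one, have distinct residue characteristics different from $p$, and are inert in $E_\infty$. We then regard them as split primes of $E_n$ for every $n\geq n_0$.

For an integer $B\geq1$, let $\Lambda_B$ be the set of nonzero $\nu\in\Z^N$ with $\sum_i\nu_i=0$ and $|\nu_i|\leq B$ for all $i$. Call $t\in(\overline{\F}_p^\times)^N$ \emph{$B$-generic} if $t^\nu=\prod_it_i^{\nu_i}$ is different from $1$ for all $\nu\in\Lambda_B$. This does not depend on the order of the $t_i$.

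\begin{thm}\label{generic}
Let $\Sigma$ be admissible and let $B\geq1$. For every sufficiently large $n$, there is an eigensystem over $E_n$ such that $\bar t_\fq$ is $B$-generic for all $\fq\in\Sigma$.
\end{thm}

\begin{proof}
Put
\[ s=\#\Sigma\cdot v_p(N!),\qquad b=p^{s+1},\qquad m=v_p(b!),\qquad k=p^m. \]
These numbers do not depend on $n$, and $m\geq s+1$. Suppose that $n\geq m$ is large and that no eigensystem over $E=E_n$ has the required property.

\medskip\noindent\emph{Step 1: the spectral side.}
The Laurent polynomial $\prod_{\fq\in\Sigma}\prod_{\nu\in\Lambda_B}(t_\fq^\nu-1)$ in the variables $t_{\fq,i}$ is nonzero modulo $p$. Divide it by one of its monomials to obtain a Laurent polynomial $\Phi$ whose constant term is prime to $p$. It is homogeneous of degree $0$ in each set of variables. Define $f_\Sigma\in\bigotimes_{\fq\in\Sigma}\cH_\fq$ by
\[ \hat f_\Sigma=\sum_{\sigma\in(S_N)^\Sigma}\sigma(\Phi)^k. \]
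Since $k$ is a power of $p$, the constant term of $\Phi^k$ is also prime to $p$. As $n>s$, (H3) gives
\begin{equation}\label{fsigma}
v_p(f_\Sigma(1))=s.
\end{equation}

Let $A$ be a finite set of split primes whose residue characteristics differ from each other and from those of $\Sigma$. Put $f_A=f_\Sigma\prod_{\fr\in A}\phi_\fr$, with the unit element at all other places. Then $\tr(f_A\mid\cM)=\sum_\alpha\alpha^k$, where $\alpha$ runs through the numbers
\[ \sigma(\Phi)\bigl((t_\fq)_{\fq\in\Sigma}\bigr)\prod_{\fr\in A}\frac{t_{\fr,i_\fr}^N}{t_{\fr,1}\cdots t_{\fr,N}} \]
for all eigensystems (with multiplicity), all $\sigma$, and all choices of indices $i_\fr$. This multiset is stable under $\Gal(\overline{\Q}_p/\Q_p)$, and by our assumption each $\alpha$ has positive valuation. So $\prod_\alpha(1-\alpha X)$ lies in $1+p\Z_p[X]$, and its logarithm lies in $p\Z_p[[X]]$. The coefficient of $X^k$ in the logarithm is $-k^{-1}\sum_\alpha\alpha^k$. Therefore
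\begin{equation}\label{spectral}
\tr(f_A\mid\cM)\equiv0\pmod{p^m}.
\end{equation}

\medskip\noindent\emph{Step 2: the auxiliary primes.}
Suppose that $J_\gamma(f_A)\neq0$, and write the characteristic polynomial of $\gamma$ as $X^N+c_1X^{N-1}+\dots+c_N$. Each $c_i$ has house at most $2^N$, and $\bar c_i=c_{N-i}/c_N$ with $c_0=1$. By (H1), $c_N$ is a unit and
\begin{equation}\label{denominators}
Qc_i\in\prod_{\fr\in A}(\fr\bar\fr)^{-Nk},
\end{equation}
where $Q$ is a power of the product of the residue characteristics of $\Sigma$. We can take $Q$ independent of $n$ and $A$, since $\hat f_\Sigma$ is.

Let $\cP$ be the set of monic $P\in E[X]$ of degree $N$ such that $QP$ has integral coefficients and all complex roots of all conjugates of $P$ have absolute value $1$. By Lemma \ref{small}(a), $\#\cP$ is at most a fixed power of $p^n$. For irreducible $P\in\cP$, the discriminant of $QP$ is a nonzero algebraic integer of bounded house, so its norm has $O(p^n)$ prime factors.

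For any fixed integer $e\geq2$, there are $p^{(e-1)n-1}$ residue classes modulo $p^{en}$ which reduce to $1+p^n$ modulo $p^{n+1}$. By Linnik's theorem \cite[Chapter 18]{IK}, each contains a prime bounded by a fixed power of $p^{en}$. Taking $e$ large enough, independently of $n$, we find a set $\cR$ of primes of $E$ over distinct rational primes $r\nmid Q$ such that
\begin{itemize}
\item $v_p(r-1)=n$, and $r$ is at most a fixed power of $p^n$;
\item every irreducible $P\in\cP$ is separable modulo every $\fr\in\cR$;
\item $\#\cR>bm\,\#\cP$.
\end{itemize}

From now on $A\subset\cR$ and $1\leq\#A\leq b$. Lemma \ref{small}(b) applies to (\ref{denominators}), with constants independent of $n$. Hence, for large $n$, every $\gamma$ with $J_\gamma(f_A)\neq0$ has its characteristic polynomial in $\cP$. In particular, its eigenvalues are units at the primes of $\cR$.

\medskip\noindent\emph{Step 3: the geometric side.}
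A central $\gamma$ which contributes is a unit of house $1$, so it lies in $\mu$. The central terms therefore add up to
\[ z_A=\#\mu\cdot\mass(\cK)\,f_\Sigma(1)\prod_{\fr\in A}\phi_\fr(1). \]
By Lemma \ref{drinfeld}(a), $v_p(\phi_\fr(1))=(N-1)n+v_p((N-1)!)$. As $N\neq p$, Lemma \ref{mass} and (\ref{fsigma}) give
\begin{equation}\label{central}
v_p(z_A)=s\ \text{ if }\#A=1,\qquad v_p(z_A)\geq n\geq m\ \text{ if }\#A\geq2.
\end{equation}

Suppose that $\gamma$ is not central and has reducible characteristic polynomial. Since $N$ is prime and $\gamma$ is semisimple, this polynomial is not a power of an irreducible one. So $\gamma$ contributes nothing, by Lemma \ref{drinfeld}(b).

Now let $P\in\cP$ be irreducible, and let $J_P$ be the sum of the $J_\gamma$ over the classes with characteristic polynomial $P$. For such $\gamma$, the group $U_\gamma(F)$ lies in the field $E[\gamma]$. This field has degree $N$ over $E$, so it does not contain $\zeta_{p^{n+1}}$. The first line of (\ref{J}) then shows that
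\[ a_P=\#\mu\cdot J_P(f_\Sigma)\in\Z_{(p)}. \]
By the second line of (\ref{J}) and Lemma \ref{drinfeld}(c), we have $J_P(f_A)=J_P(f_\Sigma)\prod_{\fr\in A}x_{P,\fr}$, with numbers $x_{P,\fr}\in\Z_{(p)}$ that do not depend on $A$.

Multiplying $\gamma$ by $\zeta\in\mu$ leaves $J_\gamma(f_A)$ unchanged. It multiplies $\det\gamma$ by $\zeta^N$, so $\mu$ acts freely on $\cP$. Let $\cP_0$ be a set of representatives for the orbits of irreducible polynomials. The trace formula and (\ref{spectral}) now read
\begin{equation}\label{key}
z_A+\sum_{P\in\cP_0}a_P\prod_{\fr\in A}x_{P,\fr}\equiv0\pmod{p^m}.
\end{equation}

\medskip\noindent\emph{Step 4: linear algebra.}
Regard $x_\fr=(x_{P,\fr})_P$ as an element of $(\Z/p^m\Z)^{\cP_0}$. This module has length at most $m\,\#\cP$, so any family of its elements has a subfamily of at most that size with the same span. Choose disjoint subsets $\cR_1,\dots,\cR_b$ of $\cR$ in turn, each of size at most $m\,\#\cP$, so that the vectors indexed by $\cR_j$ span all those indexed by $\cR\setminus(\cR_1\cup\dots\cup\cR_{j-1})$. Some prime $\fr\in\cR$ is left over. For every $j$, the vector $x_\fr$ is a linear combination of the vectors indexed by $\cR_j$.

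Let $2\leq j\leq b$. Apply (\ref{key}) and (\ref{central}) to the sets $A$ that consist of one prime from each of $\cR_1,\dots,\cR_j$. By multilinearity,
\begin{equation}\label{powers}
\sum_{P\in\cP_0}a_Px_{P,\fr}^j\equiv0\pmod{p^m}\qquad(2\leq j\leq b).
\end{equation}
The polynomial
\[ b\binom Xb=\pm X+\sum_{j=2}^b\beta_jX^j \]
maps $\Z_{(p)}$ into $b\Z_{(p)}$. Moreover $(b-1)!\,\beta_j\in\Z$, so that $p^m\beta_j\in b\Z_{(p)}$. Evaluate it at $x_{P,\fr}$, multiply by $a_P$, and sum over $P$. Using (\ref{powers}), we obtain $\sum_Pa_Px_{P,\fr}\equiv0\pmod b$. Then (\ref{key}) with $A=\{\fr\}$ gives $v_p(z_A)\geq s+1$, contrary to (\ref{central}).
\end{proof}

\section{Nonsolvable number fields ramified only at an odd regular prime}

Here we prove Theorem A. We continue to allow $p=2$ unless the contrary is stated.

\subsection*{The image of Galois}

The unique prime of $E_n$ above $p$ has residue field $\F_p$, and the cyclotomic units map onto $\F_p^\times$. So the ray class group modulo this prime is the class group. Consequently,
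\begin{equation}\label{cft}
\parbox{0.82\textwidth}{an abelian extension of $E_n$ inside $\Omega$ of degree prime to $p$ lies in the Hilbert class field of $E_n$.}
\end{equation}

In place of Dickson's classification, which is used in \cite{DGV}, we use the theorem of Larsen and Pink on sufficiently general finite subgroups \cite[Theorem 0.5]{LP}. It provides an algebraic representation $\cV$ of $\PGL_N$ over $\overline{\F}_p$ with the following property. Let $\Gamma\subset\PGL_N(\overline{\F}_p)$ be finite, and suppose that every $\Gamma$-stable subspace of $\cV$ is $\PGL_N$-stable. Then, up to conjugation and for some power $q$ of $p$,
\begin{equation}\label{lie}
\PSL_N(q)\subset\Gamma\subset\PGL_N(q)\qquad\text{or}\qquad\PSU_N(q)\subset\Gamma\subset\PGU_N(q),
\end{equation}
and the group on the left is simple. Note that this simple group contains $A_N$, as a group of permutation matrices.

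\begin{prop}\label{image}
Let $M\subset\Omega$ be a finite Galois extension of $\Q$ and let $C\geq1$. For every sufficiently large $n$, there is a finite Galois extension $L/E_n$ inside $\Omega$ whose group $\Gamma$ satisfies one of the following.
\begin{enumerate}
\item[(i)] $\Gamma$ is as in \textup{(\ref{lie})}, with $q>C$.
\item[(ii)] $\Gamma$ is a transitive subgroup of $S_N$, and $[L\cap ME_n:E_n]$ is a power of $p$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $n_0\geq3$ with $M\cap E_\infty\subset E_{n_0}$. Both $ME_{n_0}$ and the Hilbert class field of $E_{n_0}$ are linearly disjoint from $E_\infty$ over $E_{n_0}$. By the Chebotarev density theorem, there is an admissible set $\Sigma$ which contains a principal prime $\fq_0$ and whose Frobenius elements meet every conjugacy class of $\Gal(ME_{n_0}/E_{n_0})$. Passing to $E_n$ raises these elements to the power $p^{n-n_0}$. So they still meet every class of elements of order prime to $p$ in $\Gal(ME_n/E_n)$.

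Take $B\geq N$ so large that $\Lambda_B$ contains all differences of distinct weights of $\cV$, and larger than the order of any group (\ref{lie}) with $q\leq C$. Let $\overline{\rho}$ be the representation (\ref{galrep}) attached to the eigensystem of Theorem \ref{generic}.

We claim that $\overline{\rho}$ is irreducible. Suppose that it has a constituent $\tau$ of dimension $a<N$. The character $(\det\tau)^N(\det\overline{\rho})^{-a}$ has order prime to $p$, so by (\ref{cft}) it is trivial on $\Frob_{\fq_0}$. This says that $\bar t_{\fq_0}^{\,\nu}=1$ for a vector $\nu$ with $a$ entries $N-a$ and $N-a$ entries $-a$. But $\nu\in\Lambda_B$, a contradiction.

If the projective image of $\overline{\rho}$ is as in (\ref{lie}), then we are in case (i), because a $B$-generic element has order greater than $B$ in $\PGL_N$.

Otherwise the image stabilizes a subspace $W\subset\cV$ whose stabilizer $H\subset\GL_N(\overline{\F}_p)$ is a proper algebraic subgroup. For $\fq\in\Sigma$, the element $\overline{\rho}(\Frob_\fq)$ has distinct eigenvalues, so its centralizer $Z_\fq$ is a maximal torus. Distinct weights of $\cV$ take distinct values on this element. Hence $W$ is the sum of its intersections with the weight spaces of $Z_\fq$, and $Z_\fq$ lies in the identity component $H^0$.

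Since $H$ acts irreducibly, $H^0$ is reductive. Since $N$ is prime, Clifford's theorem shows that $H^0$ is either irreducible or diagonalizable. The roots of $H^0$ form a set of roots of $\GL_N$ which is stable under its own reflections. Thus the relation ``$i=j$, or $t_i/t_j$ is a root of $H^0$'' is an equivalence relation, and $H^0$ is the corresponding group of block diagonal matrices. As $H^0\neq\GL_N$, it is not irreducible. Therefore $H^0=Z_\fq$ for every $\fq\in\Sigma$.

So $\overline{\rho}$ permutes the $N$ eigenlines of $H^0$, and it does so transitively because it is irreducible. Let $L$ be the field cut out by this permutation action. Every $\fq\in\Sigma$ splits completely in $L$. By the choice of $\Sigma$, every element of order prime to $p$ in $\Gal(ME_n/E_n)$ is trivial on $L\cap ME_n$. We are in case (ii).
\end{proof}

Call the prime $N$ \emph{exceptional} if $N\leq23$, or if $N=(u^j-1)/(u-1)$ for some prime power $u$ and some $j\geq2$. There are $O(x^{1/2}\log x)$ exceptional primes up to $x$; note that $j=2$ forces $u$ to be a power of $2$. By Burnside's theorem and the classification of finite simple groups \cite{Guralnick}, a transitive group of nonexceptional prime degree $N$ either contains $A_N$ or is solvable of order dividing $N(N-1)$. For odd $p$, Dirichlet's theorem gives infinitely many $N$ to which the next statement applies.

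\begin{prop}\label{simple}
Let $p$ be odd, and let $N\not\equiv0,1\pmod p$ be a nonexceptional prime. For every sufficiently large $n$, there is a Galois extension of $E_n$ inside $\Omega$ whose group is $A_N$, $S_N$, or a group as in \textup{(\ref{lie})}.
\end{prop}

\begin{proof}
Washington \cite{Washington} proved that, for each prime $\ell\neq p$, the $\ell$-part of the class number of $E_n$ is constant for large $n$. Choose $n_1$ from which this holds for all $\ell\mid N(N-1)$, and let $M$ be the Hilbert class field of $E_{n_1}$. For these $\ell$ and for $n\geq n_1$, the field $ME_n$ contains the Hilbert $\ell$-class field of $E_n$, by a comparison of degrees.

Apply Proposition \ref{image} to $M$. In case (ii), if $\Gamma$ does not contain $A_N$, then it has a quotient of prime order $\ell\mid N(N-1)$, and $\ell\neq p$. By (\ref{cft}), the corresponding extension of $E_n$ lies in $L\cap ME_n$. This contradicts (ii).
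\end{proof}

\subsection*{Removing the ramification}

We remove the decomposition groups in two steps. The first lemma lets us avoid their elements of order prime to $p$.

\begin{lem}\label{tame}
Let $D$ be a decomposition group at a finite prime in a Galois extension of number fields inside $\Omega$, and let $\ell\neq p$ be a prime. Then $D$ has at most $\ell+1$ conjugacy classes of subgroups of order $\ell$.
\end{lem}

\begin{proof}
Wild inertia is a $p$-group. So a Sylow $\ell$-subgroup $D_\ell$ of $D$ has a cyclic normal subgroup $I$ with cyclic quotient. At most one subgroup of order $\ell$ lies in $I$. The others in $D_\ell$ are complements to $I$ in the preimage of the subgroup of order $\ell$ of $D_\ell/I$. Up to conjugacy there are at most $\#H^1(\Z/\ell\Z,I)$ of these. This cohomology group is cyclic and killed by $\ell$.
\end{proof}

There is no such bound for $\ell=p$. We deal with this prime by lifting $G$, in general position, to a Galois group which has no elements of order $p$.

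\begin{lem}\label{wild}
Let $L_0/K_0$ be a Galois extension of totally complex number fields inside $\Omega$, with group $G$ of order $g$. Let $S$ be a finite set of primes containing $p$. Suppose that all decomposition groups in $G$ above $S$ are $p$-groups, and that
\begin{equation}\label{room}
\tfrac12[K_0:\Q]\geq[L_{0,w}:\Q_p]+g+1\qquad\text{for all primes $w\mid p$ of $L_0$}.
\end{equation}
Then there is a finite extension $K/K_0$ inside $\Omega$ such that $\Gal(KL_0/K)\cong G$ and every prime of $K$ above $S$ splits completely in $KL_0$.
\end{lem}

\begin{proof}
Let $\widetilde L\subset\Omega$ be the compositum of all $\Z_p$-extensions of $L_0$. Put $X=\Gal(\widetilde L/L_0)$, $V=X\otimes_{\Z_p}\Q_p$, and $r=\frac12[K_0:\Q]$. By class field theory, $V$ is the quotient of $L_0\otimes\Q_p\cong\Q_p[G]^{2r}$ by the image of $\Z_{L_0}^\times\otimes\Q_p$. By Dirichlet's unit theorem, $\Z_{L_0}^\times\otimes\Q_p$ is isomorphic to a submodule of $\Q_p[G]^r$. So $V$ contains $\Q_p[G]^r$.

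For a prime $w$ of $L_0$ above $S$, let $X_w\subset X$ be the decomposition group, and let $V_w\subset V$ be the $\Q_p[G]$-module that it generates. The $\Z_p$-rank of $X_w$ is at most $[L_{0,w}:\Q_p]+1$ if $w\mid p$, and at most $1$ otherwise. By (\ref{room}) and semisimplicity, $V/V_w$ contains $\Q_p[G]^g$.

Let $\cF$ be the free group on $g$ generators, mapped onto the $g$ elements of $G$, and let $R$ be the kernel. We use two classical facts. The Fox derivatives give an embedding of $G$-modules $\partial:R^{\mathrm{ab}}\to\Z[G]^g$ \cite[Chapter II, \S5]{Brown}, and the group $\cF/[R,R]$ is torsion-free \cite{Higman}.

Choose lifts $y_1,\dots,y_g\in\Gal(\widetilde L/K_0)$ of the elements of $G$. For $v=(v_i)\in X^g$, let $\theta_v:\cF\to\Gal(\widetilde L/K_0)$ send the $i$th generator to $v_iy_i$. Its restriction to $R$ induces a $G$-linear map $\lambda_v:R^{\mathrm{ab}}\otimes\Q_p\to V$. For $v\in V^g$, let $\kappa_v:\Q_p[G]^g\to V$ be the map $(a_i)\mapsto\sum_ia_iv_i$.

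The map $x\mapsto\theta_v(x)\theta_0(x)^{-1}$ is the crossed homomorphism $\cF\to X$ with values $v_i$ on the generators, so $\lambda_v=\lambda_0+\kappa_v\partial$. By semisimplicity, $\lambda_0=\kappa_{v'}\partial$ for some $v'\in V^g$. Thus $\lambda_v=\kappa_{v+v'}\partial$. For each of the finitely many $w$, the set of $v\in V^g$ for which $\kappa_{v+v'}$ induces an injection into $V/V_w$ is Zariski open and nonempty. The lattice $X^g$ is Zariski dense in $V^g$, so we can choose $v\in X^g$ in all these sets.

Let $H$ be the closure of $\theta_v(\cF)$. It maps onto $G$. Its subgroup $Y=H\cap X$ is the closure of $\theta_v(R)$. By the choice of $v$, the map $\lambda_v$ identifies $Y$ with $R^{\mathrm{ab}}\otimes\Z_p$, and $Y\cap X_w=0$ for every $w$ above $S$.

We claim that $H$ has no element of order $p$. Let $C\subset G$ be a subgroup of order $p$. Since $\cF/[R,R]$ is torsion-free, its extension class has nonzero restriction to $H^2(C,R^{\mathrm{ab}})$. This group maps isomorphically to $H^2(C,R^{\mathrm{ab}}\otimes\Z_p)$, and the class goes to that of $H$. So $H\to G$ does not split over $C$. As $Y$ is torsion-free, the claim follows.

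Let $D\subset\Gal(\widetilde L/K_0)$ be the decomposition group of a prime above $w$. Then $D\cap H$ meets $X$ in $X_w\cap Y=0$. So it embeds in a decomposition group in $G$, and is a finite $p$-group. By the claim, $D\cap H=1$.

Finally, let $Z$ be the union of all decomposition groups above $S$ in $\Gal(\widetilde L/K_0)$. The set $Z\setminus X$ is compact and disjoint from $H$. The open subgroups $H_j=H\cdot p^jX$ decrease to $H$, so some $H_j$ is disjoint from $Z\setminus X$. Let $K$ be its fixed field. Then $\Gal(KL_0/K)=H_j/(H_j\cap X)\cong G$, and all decomposition groups above $S$ in this quotient are trivial.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $g=\#G$. The number $t$ of primes of $E_\infty$ above $S$ is finite. Put
\[ j_0=1+t\sum_{\ell\mid g}(\ell+1), \]
where $\ell$ runs over primes. Choose $N$ as in Proposition \ref{simple} with $N>4gj_0$ and $N\geq2g(g+2)$. Let $L_0/E_n$ be the resulting extension and $\Gamma$ its group. In every case $\Gamma$ contains $A_N$.

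For $1\leq j\leq j_0$, let $\iota_j:G\to A_N\subset\Gamma$ be the embedding given by an action on $N$ letters with $2j$ regular orbits and all other letters fixed. Let $x\in G$ have prime order $\ell\neq p$. The permutation matrix of $\iota_j(x)$ over $\overline{\F}_p$ has a fixed space of dimension
\[ N-2jg(1-1/\ell)>N/2. \]
This is its largest eigenspace. The dimension of the largest eigenspace is unchanged by conjugation and by scalars. So subgroups of order $\ell$ of $\iota_j(G)$ and of $\iota_{j'}(G)$ are never conjugate in $\Gamma$ when $j\neq j'$.

The decomposition groups above $S$ form at most $t$ conjugacy classes in $\Gamma$. By Lemma \ref{tame}, there are fewer than $j_0$ values of $j$ for which $\iota_j(G)$ shares an element of prime order $\ell\neq p$ with one of these groups. Choose another $j$, and let $K_0$ be the fixed field of $\iota_j(G)$. Then all decomposition groups of $L_0/K_0$ above $S$ are $p$-groups.

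It remains to check (\ref{room}). A decomposition group $D\subset\Gamma$ above $p$ is solvable, so it does not contain the simple socle $\Gamma_0$ of $\Gamma$. Hence $\Gamma_0$ acts faithfully on $\Gamma_0/(\Gamma_0\cap D)$. As $\Gamma_0$ has an element of prime order $N$, we get $[\Gamma:D]\geq N$. With $\delta=[L_{0,w}:\Q_p]$, this gives $[L_0:\Q]\geq N\delta$, and so
\[ \tfrac12[K_0:\Q]\geq\frac{N\delta}{2g}\geq(g+2)\delta\geq\delta+g+1. \]
Lemma \ref{wild} now provides $K$, and we take $L=KL_0$.
\end{proof}

\section{Number fields ramified only at $2$}

Now let $p=2$. Proposition \ref{simple} is not available, since $N-1$ is even. However, both alternatives of Proposition \ref{image} produce elements of order $N$, and this is enough for Theorem B.

\begin{proof}[Proof of Theorem B]
Take $N=\ell$. Let $t$ be the number of primes of $E_\infty$ above $S$, and put $u=k+t(N+1)$. Apply Proposition \ref{image} repeatedly. At each stage, let $M$ be the Galois closure of all the fields constructed so far, and let $C=[M:\Q]$. One of the two alternatives occurs infinitely often. Keep $u$ extensions $L_i/E_{n_i}$ of that type, in the order of their construction, and call their groups $\Gamma_i$. Let $n=\max_in_i$ and $L=L_1\cdots L_u$, so that
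\[ \Gamma=\Gal(L/E_n)\subset\Gamma_1\times\dots\times\Gamma_u. \]
We claim that $\Gamma$ contains a product $C_1\times\dots\times C_u$ with each $C_i\subset\Gamma_i$ of order $N$.

\medskip\noindent\emph{Case \textup{(i)}.}
The socles of the $\Gamma_i$ are nonabelian simple groups of strictly increasing order, and each $\Gamma_i$ is abelian modulo its socle. The image of $\Gamma$ in $\Gamma_i$ is normal of $2$-power index, so it contains the socle. The commutator subgroup of $\Gamma$ is therefore a subdirect product of pairwise nonisomorphic simple groups. By Goursat's lemma it is their full product. Each factor contains $A_N$, and the claim follows.

\medskip\noindent\emph{Case \textup{(ii)}.}
Let $M_i$ be the field used to construct $L_i$. We know that $N$ divides $\#\Gamma_i$, while $L_i\cap M_iE_{n_i}$ and $E_n$ are $2$-extensions of $E_{n_i}$. Hence $N$ divides $[L_iM_iE_n:M_iE_n]$. Since $M_i$ contains $L_1,\dots,L_{i-1}$, this degree divides $[L_1\cdots L_iE_n:L_1\cdots L_{i-1}E_n]$. Thus $N^u$ divides $\#\Gamma$. As $N^2\nmid\#\Gamma_i$, a Sylow $N$-subgroup of $\Gamma$ is a Sylow subgroup of $\prod_i\Gamma_i$, and so it has the required form.

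\medskip
Define the \emph{support} of a subgroup of $\Gamma$ to be the set of $i$ for which its projection to $\Gamma_i$ is nontrivial. Conjugate subgroups have the same support. By Lemma \ref{tame}, the subgroups of order $N$ of the decomposition groups above $S$ have at most $t(N+1)$ different supports. Delete from $\{1,\dots,u\}$ one index in each of these supports, and let $I$ consist of $k$ of the remaining indices. Then $\prod_{i\in I}C_i\cong(\Z/\ell\Z)^k$ meets every decomposition group above $S$ trivially. We take $K$ to be its fixed field in $L$.

In particular, every odd prime power divides the degree of a subfield of $\Omega$, and the fields $E_n$ account for the powers of $2$. For the last assertion of the theorem, take the Galois closure of the compositum of finitely many of these fields with the nonsolvable field of Demb\'el\'e \cite{Dembele}.
\end{proof}

\section{Every finite group for every prime?}

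One would like Theorem A to hold for all $p$. We have not proved this, and the two missing cases present different obstacles.

For irregular $p$, Lemma \ref{mass} fails. The valuation of the central term in (\ref{central}) then grows linearly with $n$. To detect that term, the exponent $k$ would have to grow with $n$ as well, and Lemma \ref{small} would no longer control the remaining terms.

For $p=2$, the only missing step is Proposition \ref{simple}. A solvable group in case (ii) of Proposition \ref{image}, such as the dihedral group of order $2N$, may have a $2$-group as its largest abelian quotient. Washington's theorem says nothing about such quotients. Indeed, the number of quadratic extensions of $E_n$ inside $\Omega$ grows exponentially with the degree of $E_n$, so a fixed set $\Sigma$ cannot exclude them all. If a nonsolvable group occurs in Proposition \ref{image} for infinitely many nonexceptional $N$, then the proof of Theorem A applies to $p=2$ without change.

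Finally, all our fields contain $E_n$. We therefore say nothing about the question raised in \cite{DGV} of finding a totally real nonsolvable field ramified only at one of these small primes.

\end{document}
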